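\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[titletoc]{appendix}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\p{\partial}
\def\f{\frac}
\def\eps{\varepsilon}
\def\bu{\mathbf{u}}
\def\bw{\mathbf{w}}
\def\bm{\mathbf{m}}
\def\bn{\mathbf{n}}
\def\bt{\boldsymbol{\tau}}
\def\bL{\mathbf{L}}
\def\X{\mathcal{X}}
\def\A{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\hF{\widehat F}
\def\jY{\langle Y\rangle}
\def\jF{\langle F\rangle}
\def\dv{\operatorname{div}}
\def\rot{\operatorname{rot}}

\begin{document}

\title{Vanishing viscosity limit and suppression of separation for 2D steady flow past an obstacle in the Prandtl-Hartmann regime}
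\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady flow past an arbitrary smooth obstacle for the 2-D Navier-Stokes equations with Hartmann friction $N\bu$ and no-slip boundary condition. Its boundary layer equation is the magnetic Prandtl model in the Prandtl-Hartmann regime, with a slip velocity that changes sign. This model has an attached solution above a critical friction $N_c$ and none below it. Our main result justifies the boundary layer expansion in $L^\infty$ around the whole body, both stagnation points included. The only assumptions are that $N>N_c$ and that $N$ exceeds an absolute constant times the strain rate at the two stagnation points. For all small viscosities we obtain exact solutions which have no eddy and converge to the potential flow. For a class of bodies that includes thin ellipses placed across the stream, the second assumption follows from the first, and $N_c$ is the exact threshold for the existence of such flows. The proof rests on an estimate without loss for the stream function divided by the normalized layer profile.
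\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\mathbb R^2$ be the exterior of a smooth Jordan curve $\Gamma$. We consider the behavior, as $\eps\to0$ with $N>0$ fixed, of the system
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\bu^\eps\cdot\nabla\bu^\eps+\nabla p^\eps-\eps\Delta\bu^\eps+N\bu^\eps=0,\qquad \dv\bu^\eps=0\quad\text{in }\Omega,\\
&\bu^\eps|_\Gamma=0,\qquad \bu^\eps-\mathbf e_1\in H^2(\Omega).
\end{aligned}\right.
\end{equation}
This is the quasi-two-dimensional magnetohydrodynamic (MHD) system of Sommeria and Moreau \cite{SM}. It models a liquid metal flowing past a cylinder whose axis is parallel to a strong magnetic field, and the Hartmann friction $N$ is proportional to the field strength. The same system describes a rotating fluid with Ekman friction \cite{WS}.

Let $\bu^E=\nabla\Phi=\nabla^\perp\psi^0$ be the potential flow without circulation, so that $\psi^0$ is harmonic, $\psi^0|_\Gamma=0$ and $\bu^E-\mathbf e_1=O(|x|^{-2})$. It satisfies everything in \eqref{NS} except the no-slip condition. Near $\Gamma$ we use the arclength $s$ and the distance $d$ to $\Gamma$. The frame $(\bt,\bn)$ is positively oriented, with $\bn$ pointing into the fluid. Set
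\[
U(s):=\bu^E\cdot\bt|_\Gamma,\qquad b(s):=U'(s).
\]
By conformal mapping, $\bu^E$ has exactly two zeros in $\overline\Omega$, the front and rear stagnation points $s_-,s_+\in\Gamma$, and $b(s_-)>0>b(s_+)$. The strain rates there are denoted by
\[
a_\pm:=|U'(s_\pm)|,\qquad a:=\max(a_-,a_+).
\]

In the variable $Y=d/\sqrt\eps$, the formal boundary layer equation for \eqref{NS} is the Prandtl-Hartmann system
\begin{equation}\label{PH}
uu_s+vu_Y-u_{YY}+N(u-U)=UU',\qquad u_s+v_Y=0,\qquad (u,v)|_{Y=0}=0,\quad u|_{Y=\infty}=U .
\end{equation}
For $U\equiv1$ and $N=1$, this is the magnetic Prandtl model derived by G\'erard-Varet and Prestipino \cite{GVP} and studied by Gao, Li and Yao \cite{GLY}. Since our $U$ changes sign, we write $u=Uh$, $F=\int_0^Yh\,dY'$ and $v=-(UF)_s$. Then \eqref{PH} becomes
\begin{equation}\label{heq}
U(hh_s-F_sh_Y)+b(h^2-Fh_Y-1)+N(h-1)-h_{YY}=0 .
\end{equation}
Taking $F$ as an independent variable (the von-Mises transformation) and $W=h^2$ as the unknown, we get
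\begin{equation}\label{Weq}
E(W):=\X W-\sqrt W\,W_{FF}+2b(W-1)+2N(\sqrt W-1)=0,\qquad \X:=U\p_s-bF\p_F .
\end{equation}

\begin{defi}\label{def}
An \emph{attached layer} is a smooth solution $W\le1$ of \eqref{Weq} on $(\Gamma\setminus\{s_\pm\})\times(0,\infty)$ such that
\[
c\min(F,1)\le W\le C\min(F,1),
\]
where $c,C>0$ can be chosen uniformly for $s$ outside any given neighborhood of $s_+$. We let $N_c$ be the infimum of the $N>0$ for which an attached layer exists.
\end{defi}

In other words, the wall shear of an attached layer does not vanish between the two stagnation points. Our first result locates the threshold.

\begin{theo}[Separation Threshold]\label{T1}
An attached layer exists for every $N>N_c$, and
\[
a_+\le N_c\le\max_\Gamma(-U').
\]
In particular $N_c=2$ for the unit circle. For the ellipse $x_1^2/\sigma^2+x_2^2=1$ we have $a=1+\sigma$, while $N_c\to\infty$ as $\sigma\to0$.
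\end{theo}

Our second and main result shows that the attached layer describes an exact solution of \eqref{NS}. Fix $d_0>0$ such that $(s,d)$ are coordinates for $d\le 3d_0$. Fix also a cutoff $0\le\chi\le1$, with $\chi(d)=1$ for $d\le d_0$ and $\chi(d)=0$ for $d\ge2d_0$, and put
\[
H:=1-\chi(d)\big(1-h(s,d/\sqrt\eps)\big)\quad\text{in }\Omega .
\]
Let $\A_m$ be the set of $g\in C^m(\Gamma\times[0,\infty))$ with $|\p_s^i\p_Y^jg|\le C\jY^{-m}$ for $i+j\le m$.

\begin{theo}[Vanishing Viscosity Result]\label{T2}
There is an absolute constant $K\ge2$ with the following property for every smooth Jordan curve $\Gamma$.

\smallskip
{\rm(1)} Let $N\ge Ka$, and let $W=h^2$ be an attached layer (one exists if $N>N_c$). Then $h$ extends across $s_\pm$, with $1-h\in\A_3$ and $h_Y(s,0)>0$ on $\Gamma$. For all sufficiently small $\eps>0$, the system \eqref{NS} has a solution, isolated in $\mathbf e_1+H^2(\Omega)$, such that
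\begin{gather}
|\bu^\eps-H\bu^E|\le C\sqrt\eps\,H\quad\text{in }\Omega,\qquad \|\bu^\eps-\bu^E\|_{L^2(\Omega)}\le C\eps^{1/4},\label{m1}\\
\big\|\sqrt\eps\,\p_d(\bu^\eps\cdot\bt)-Uh_Y(\cdot,0)\big\|_{C^1(\Gamma)}\le C\sqrt\eps ,\label{m2}
\end{gather}
where $C$ is independent of $\eps$. This flow does not separate: its wall shear has exactly two zeros, and it has no stagnation point and no closed streamline in $\Omega$. Its stream function, normalized by $\psi^\eps|_\Gamma=0$, satisfies
\begin{equation}\label{m3}
\eps^{-1/2}\psi^\eps(s,\sqrt\eps\,Y)\to U(s)\int_0^Yh\,dY'\quad\text{in }C^1_{\rm loc}(\Gamma\times(0,\infty)).
\end{equation}

{\rm(2)} Conversely, let $N>0$ be arbitrary. Suppose that a sequence of solutions of \eqref{NS} with $\eps\to0$ satisfies \eqref{m3} for some profile with $1-h\in\A_3$, $h>0$ for $Y>0$, and $h(s,0)=0<h_Y(s,0)$. Then $h^2$ is an attached layer, and hence $N\ge N_c$.
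\end{theo}

\begin{coro}
For every obstacle, the conclusions of Theorem \ref{T2}(1) hold when $N\ge K\max_\Gamma|U'|$. If $N_c\ge Ka$, as is the case for all sufficiently thin ellipses in Theorem \ref{T1}, they hold for every $N>N_c$ and fail for every $N<N_c$.
\end{coro}

\begin{rema}
Away from $s_\pm$, the pressure gradient may be adverse and much larger than the friction. We do not assume that $h$ is concave or close to the Hartmann profile, nor that the body is symmetric or convex.
\end{rema}

\begin{rema}
We have not optimized $K$. Some condition at the rear point is needed for an expansion that is uniform up to $s_+$: according to Leibovich \cite{Lei}, there is no steady rear stagnation point profile when $N<2a_+$. The range $N_c<N<Ka$, which is nonempty for the circle, is not treated here; see \cite{PC} for a formal description of the rear region. We also make no claim about uniqueness among all solutions, about stability in time, or about the MHD system with induction.
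\end{rema}

The works closest to these results fall into three groups.

\textbf{(I) Results on the steady boundary layer equations.}
The classical theory, including its MHD version, is in the book of Oleinik and Samokhin \cite{OS}. Higher regularity was obtained by Guo and Iyer \cite{GI1} and by Wang and Zhang \cite{WZ}. For separation under an adverse pressure gradient we refer to \cite{DM,SWZ,DGIM}.

\textbf{(II) Results on the steady vanishing viscosity limit.}
Guo and Nguyen \cite{GN} justified the Prandtl expansion over a moving plate. On a motionless wall, G\'erard-Varet and Maekawa \cite{GVM} and Chen, Wu and Zhang \cite{CWZ} treated forced shear flows. Guo and Iyer \cite{GI2} treated short plates, Gao and Zhang \cite{GZ} longer plates with concave profiles, and Iyer and Masmoudi \cite{IM} the semi-infinite plate near the Blasius profile. In these works the slip velocity is positive, and the domain is either periodic or has artificial inflow data. Closed boundaries have been handled when the wall rotates \cite{FGLT,PZ}. Strong suction, which makes the boundary noncharacteristic, is treated in \cite{MWWWW}. We know of no earlier justification of a steady boundary layer expansion around a closed, motionless, impermeable no-slip body placed in a stream.

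\textbf{(III) Results on boundary layers with a magnetic field.}
That a magnetic field can prevent separation was predicted at the level of the boundary layer equations by Leibovich \cite{Lei} and Buckmaster \cite{Bu}; see \cite{WS} for the rotating analogue. The role of the sign of $N+U'$, and the threshold for the circle in Theorem \ref{T1}, go back to these papers (see also \cite{OS}). For constant $U$, Xie and Yang \cite{XY} proved the analytic stability of the Hartmann layer in the unsteady model. Gao, Li and Yao \cite{GLY} proved local higher regularity and small-data convergence to the Hartmann layer in the steady model. These results concern the reduced equation only. For the unreduced unsteady equations, Tollmien-Schlichting instability persists in this regime \cite{LYZ}. Steady MHD layers with a tangential field in a rotating disk are constructed in \cite{GLZ}. Theorem \ref{T2} shows that the steady Prandtl-Hartmann model, and the suppression of separation that it predicts, describe solutions of the viscous system \eqref{NS}.

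\medskip
\textbf{Notations:} We write $\nabla^\perp=(\p_2,-\p_1)$, $\rot\mathbf f=\p_2f_1-\p_1f_2$, $\jY=1+Y$, $\jF=1+F$ and $\hF=1-e^{-F}$. Repeated indices are summed, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. The relation $A\sim B$ means $cB\le A\le CB$. The constants $c,C$ may depend on $\Gamma$, $N$ and the layer, but not on $\eps$, while $C_0$ always denotes an absolute constant. For uniformly parabolic equations we use the comparison principle, the Krylov-Safonov estimates, the interior $W^{2,p}$ and Schauder estimates and the solvability of the Dirichlet problem, as in \cite{Lieb}.

\section{Difficulties and outline of the proof}

We first discuss the stability of the approximate solution $\bu_a$. Its gradient has size $\eps^{-1/2}$ in the layer, so a friction independent of $\eps$ cannot close the usual energy estimate. On a plate, Guo and Iyer \cite{GI1,GI2} overcame this by dividing the stream function $\phi$ of the perturbation by the tangential velocity. That quotient is singular at stagnation points. We divide only by the normalized profile, and set
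\[
q:=\phi/H,\qquad M:=\bu_a/H .
\]
The linearized Euler operator then has the exact form
\begin{equation}\label{key}
\bu_a\cdot\nabla\Delta\phi+\nabla^\perp\phi\cdot\nabla\rot\bu_a=\p_j\p_k\big[H^2(M_j\p_kq-q\,\p_kM_j)\big],
\end{equation}
in which $\nabla M$ is bounded uniformly in $\eps$. When the equation is tested against $q$, the viscous and friction terms produce the coefficient $NH-\eps\Delta H$. This equals $N$ for the Hartmann profile, which gives coercivity near the stagnation points. Elsewhere we gain coercivity from a weight that decreases along the flow, an idea used on a plate in \cite{GZ}. The weight leaves a compact error term. We remove it by a uniqueness theorem for the linearized inviscid problem.

The second difficulty is the construction of $\bu_a$. The vector field $U\p_s$ degenerates at $s_\pm$, and the two arcs carry two separate parabolic problems, whose solutions must join smoothly at the rear point. Each derivative in $s$ adds $b$ to the zero-order coefficient of the linearized equation, and each power of decay in $Y$ has a similar cost. Thus only finitely many derivatives and polynomial decay are available. Our expansion has a fixed number of terms, so only a fixed amount of regularity is needed. This is the origin of the constant $K$.

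\section{Existence and regularity for the Prandtl-Hartmann system}\label{S3}

On each arc of $\Gamma\setminus\{s_\pm\}$ we use the travel time $t\in\mathbb R$, defined by $ds/dt=U$. Then $\X=\p_t-bF\p_F$, and $s\to s_\pm$ as $t\to\pm\infty$.

For local estimates near a point $s_0$ of an arc, put
\[
z=\f{s-s_0}{U(s_0)},\qquad \widetilde U=\f{U(s)}{U(s_0)},\qquad \psi=\widetilde UF,\qquad w=\widetilde U^2W .
\]
Then $\widetilde U_z=b$, $\p_z=\widetilde U^{-1}\X$, $\psi\p_\psi=F\p_F$, and
\begin{equation}\label{loc}
w_z-\sqrt w\,w_{\psi\psi}=2\widetilde U(b+N)-2N\sqrt w .
\end{equation}
On a $z$-interval independent of $s_0$, we have $\widetilde U\sim1$ and all derivatives of $\widetilde U$ are bounded uniformly in $s_0$. Those of order at least two tend to zero as $s_0\to s_\pm$. The estimates for \eqref{loc} near the wall are proved in Lemma \ref{LA2}.

\subsection{Comparison with the Hartmann layer}

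Let $\bar h$ be the Hartmann profile $1-e^{-\sqrt NY}$, regarded as a function of its stream function $F$, and let $\overline W=\bar h^2$. Then $\overline W\sim\hF$ and $\bar h\overline W_{FF}=-2N(1-\bar h)$. So $\overline W$ is concave and $0\le F\overline W_F\le\overline W$. For $\theta=\theta(t)>0$ we compute
\begin{equation}\label{bar}
E(\theta^2\overline W)=2\theta\theta'\overline W+2N\big[(\theta^3-1)(1-\bar h)+(\theta-1)\bar h\big]+b\big[2(\theta^2\overline W-1)-\theta^2F\overline W_F\big].
\end{equation}
Where $\theta\bar h\le1$, the last term has modulus at most $2|b|$.

\begin{lemm}\label{L1}
Let $0<W\le1$ solve \eqref{Weq} for $t_0\le t\le t_1$, with $W\sim\hF$, and assume $|b|\le\beta$ there.

{\rm(i)} If $\theta'=N(1-\theta)-\beta$ and $0<\theta(t_0)<1-\beta/N$, then the inequality $W\ge\theta^2\overline W$ propagates from $t_0$ to $t_1$.

{\rm(ii)} If $\theta'=N(1-\theta)+\beta$ and $\theta(t_0)\ge1+\beta/N$, then the inequality $W\le\theta^2\overline W$ propagates.

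The same holds for solutions $0<W\le1$ on a bounded rectangle, when the inequality is true on its parabolic boundary.
\end{lemm}

\begin{proof}
In case (i), $\theta\le1$ and $\theta'\ge0$, so \eqref{bar} gives $E(\theta^2\overline W)\le2\theta'-2N(1-\theta)+2\beta=0$. In case (ii), $\theta\ge1$ and $\theta'\le0$. Only the set where $\theta^2\overline W<W\le1$ matters, and there $E(\theta^2\overline W)\ge2\theta'+2N(\theta-1)-2\beta=0$. The bounded function $W-\theta^2\overline W$ therefore satisfies a differential inequality for the operator
\[
\X-h\p_F^2+2b+\f{2N-\theta^2\overline W_{FF}}{h+\theta\bar h}.
\]
By concavity, the zero-order coefficient is at least $-2\beta$. The maximum principle applies, with the penalization $e^{Ct}(1+F)$ at infinity.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\emph{Step 1: Existence.} Suppose that $\underline W\le1$ is a smooth subsolution satisfying the bounds of Definition \ref{def}. Solve \eqref{Weq} on $(-n,n)\times(1/n,n)$ with the values of $\underline W$ on the parabolic boundary. The solution satisfies $\underline W\le W_n\le1$. For each $t_1$, Lemma \ref{L1}(ii) with a large constant $\theta$ gives $W_n\le\theta^2\overline W$ for $t\le t_1$. By interior estimates, a subsequence converges to an attached layer.

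An attached layer for one value of $N$ is a subsolution for every larger value, since $W\le1$. Hence attached layers exist for all $N>N_c$. For small constant $\theta$, \eqref{bar} gives $E(\theta^2\overline W)=-2(N+b)+O(\theta)$, which is negative if $N>\max(-b)$. Thus $N_c\le\max(-U')$.

\emph{Step 2: A necessary condition.} Take an attached layer on the arc where $U>0$. Use the variables $(s,\psi)$ with $\psi=UF$, and let $u=Uh$. The function $D=U^2-u^2$ satisfies $0\le D\le U^2$ and $D_s\le uD_{\psi\psi}$. Since $\Phi_s=U\ge u$, the function $U_{\max}^2e^{\Phi(s)-\Phi(s_-)-\psi}$ is a supersolution, so it dominates $D$. From $U-u\le\min(U,D/U)$ we obtain
\begin{equation}\label{Iup}
I(s):=\int_0^\infty\psi(U-u)\,d\psi\le U\Big(1+\operatorname*{osc}_\Gamma\Phi+2\log\f{U_{\max}}U\Big)^2 .
\end{equation}
On the other hand, $(U-u)_s=\f12D_{\psi\psi}-(U'+N)(U-u)/u$. We multiply by $\psi$ and integrate, which is justified by Lemma \ref{LA2} and the exponential decay of $D$. This gives
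\begin{equation}\label{Ilow}
I'\ge\f12U^2-(U'+N)\f IU\qquad\text{wherever }U'+N\le0 .
\end{equation}
If $N<a_+$, then the positive function $I$ increases near $s_+$, whereas \eqref{Iup} forces $I\to0$. So $N_c\ge a_+$. For the unit circle $U=2\sin s$, and the two bounds for $N_c$ both equal $2$.

\emph{Step 3: Ellipses.} On the upper arc let $\xi=x_1/\sigma$ and $\ell^2=\sigma^2(1-\xi^2)+\xi^2$. Then $\Phi=(1+\sigma)\xi$ and
\[
ds=\f{\ell\,d\xi}{\sqrt{1-\xi^2}},\qquad U=\f{(1+\sigma)\sqrt{1-\xi^2}}{\ell},\qquad U'=-\f{(1+\sigma)\xi}{\ell^4}.
\]
Thus $a=1+\sigma$. Fix $N$ and let $\xi_0=\min\{1/2,(4N)^{-1/3}\}$. For $\sigma\le\xi\le\xi_0$ we have $U'\le-N$, $U\sim1/\xi$ and $ds\sim\xi\,d\xi$. By \eqref{Ilow}, $(UI)'\ge\f12U^3-(N/U)\,UI$ on this interval. Hence $UI\ge c_N/\sigma$ at $\xi=\xi_0$ for small $\sigma$. But \eqref{Iup} gives $UI\le C_N\log^2(1/\sigma)$ at the same point. So for small $\sigma$ there is no attached layer with this $N$, and by Step 1 none with a smaller $N$. \qed

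\subsection{Uniform estimates up to the stagnation points}

From now on we divide $\bu^\eps$ and $\eps$ by $N$. The size of the velocity at infinity plays no role below, so we may assume
\[
N=1,\qquad \eps=\delta^2,\qquad Y=d/\delta .
\]
The condition $N\ge Ka$ then says that $a$ is small. Given an integer $m\ge 12$, the phrase ``$a$ is small'' will mean $a\le\kappa(m)$, and $m^*$ will denote a sufficiently large integer. Both $\kappa(m)$ and $m^*$ \emph{depend only on $m$}.

Let $W$ be an attached layer. The linearization of $E$ at $W$ is
\[
P=\X-h\p_F^2+V,\qquad V=2b+\f{2-W_{FF}}{2h}=b+\f{1+b}W-\f{\X W}{2W},
\]
where the second formula for $V$ follows from \eqref{Weq}.

\begin{lemm}\label{L2}
If $a$ is small, then $W\sim\hF$ uniformly on both arcs, and $|V|\le C/\hF$. For $s$ in a neighborhood of $\{s_\pm\}$,
\begin{equation}\label{near}
|h-\bar h|\le3a\bar h,\qquad h(2-W_{FF})\ge\f32,\qquad V\ge\f1{2W}.
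\end{equation}
\end{lemm}

\begin{proof}
Apply Lemma \ref{L1} with $\beta=2a$ near each end of the arc. Near $s_+$ we start from a fixed large time and let $t\to\infty$. Near $s_-$ we let $t_0\to-\infty$, keeping $\theta(t_0)$ fixed, as Definition \ref{def} allows. This gives the first inequality in \eqref{near}, and therefore $W\sim\hF$. Lemma \ref{LA2} then gives $|\X W|\le C\hF$, so $|V|\le C/\hF$.

For $s_0$ close to $s_\pm$, the solution of \eqref{loc} satisfies $|w-\overline W(\psi)|\le C_0a$ for $|z|\le1$. By Lemma \ref{LA2}, $|w_{zz}|\le C_0$ for $|z|\le1/2$. Interpolation gives $|w_z|\le C_0\sqrt a$ at $z=0$, and hence $|\X W|\le1/4$ for small $a$. The other two inequalities follow from the identity $h(2-W_{FF})=2+2b(1-W)-\X W$.
\end{proof}

\begin{lemm}\label{L3}
Let $a$ be small, and let $l$ be an integer with $|l|\le m+1$.

{\rm(i)} Suppose that on an arc $|(P+lb)G|\le A\jF^{-m}$, and that $|U|\,|G|\,\jF^m/\hF$ is bounded. Then $|G|\le CA\hF\jF^{-m}$.

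{\rm(ii)} If $f$ is locally Lipschitz and $|f|\le A\jF^{-m}$, then $(P+lb)G=f$ has a solution obeying this bound.

{\rm(iii)} We have $0\le1-W\le C\jF^{-m}$.
\end{lemm}

\begin{proof}
Choose positive smooth functions $g_1,g_2$ on $(0,\infty)$ such that
\[
g_1=F-F^{5/4},\quad g_2=F^{1/2}\quad\text{near }0,\qquad g_1=F^{-m},\quad g_2=F^{1-m}\quad\text{for large }F .
\]
They satisfy $g_i''\le C_mg_i$ and $|Fg_i'|\le C_mg_i$. After a dilation $F\mapsto F/r_m$ we may assume $g_i''\le g_i/8$. Let $B_i=e^{\Lambda\Phi(s)}g_i$. For $|l|\le m+3$ we have
\[
e^{-\Lambda\Phi}(P+lb)B_i=\Lambda U^2g_i-bFg_i'-hg_i''+(V+lb)g_i .
\]
In a fixed neighborhood of $\{s_\pm\}$, this is at least $g_i/(4W)$, by \eqref{near} and the smallness of $a$. Outside this neighborhood and for small $F$, the term $-hg_i''\ge cF^{-5/4}g_i$ dominates $Cg_i/\hF$. For the remaining values of $F$, the term $\Lambda U^2g_i$ dominates once $\Lambda$ is large. Therefore
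\[
(P+lb)B_1\ge c\jF^{-m},\qquad (P+lb)B_2>0 .
\]

For (i), note that $(P+lb)(U^{-2}B_2)=U^{-2}(P+(l-2)b)B_2>0$. The ratio $(\pm G-c^{-1}AB_1)/(U^{-2}B_2)$ thus has no positive interior maximum. It tends to zero as $t\to\pm\infty$, as $F\to0$ and as $F\to\infty$. Hence it is nonpositive.

For (ii), solve with zero data on an increasing sequence of rectangles, compare with $c^{-1}AB_1$, and pass to the limit.

For (iii), the function $D=1-W$ satisfies
\begin{equation}\label{Deq}
\X D-hD_{FF}+\Big(2b+\f2{1+h}\Big)D=0 .
\end{equation}
The zero-order coefficient is bounded, and is at least $1/2$ near $s_\pm$. As above, $e^{\Lambda\Phi}(1+F/r_m)^{-m}$ and $U^{-2}e^{\Lambda\Phi}(1+F)$ are strict supersolutions for suitable $r_m$ and $\Lambda$. The argument for (i) applies with these two functions.
\end{proof}

\subsection{Higher regularity and the linearized system}

The linearization of \eqref{PH}, acting on a stream function $\varphi(s,Y)$, is
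\[
\cL\varphi:=Uh\varphi_{sY}+(Uh)_s\varphi_Y+v\varphi_{YY}-Uh_Y\varphi_s+\varphi_Y-\varphi_{YYY}.
\]

\begin{prop}\label{P1}
Given $m$, let $a$ be small and let $W=h^2$ be an attached layer.

{\rm(i)} We have $1-h\in\A_m$ and $h\sim\min(Y,1)$. At $s=s_\pm$,
\begin{equation}\label{abs}
h\ge C_0^{-1}\min(Y,1),\qquad |\p_Y^j(1-h)|\le C_0\jY^{-8}\quad(j\le4).
\end{equation}

{\rm(ii)} For $f\in\A_{m^*}$, the problem $\cL\varphi=f$, $\varphi=\varphi_Y=0$ at $Y=0$, has a solution with $\varphi_Y\in\A_m$. If $f$ vanishes on $s=s_\pm$, then so does $\varphi$.
\end{prop}

\begin{proof}
Let $\cS^k_m$ be the class of functions $g(s,F)$ on the two open arcs such that
\[
|(U\p_s)^{j_1}(F\p_F)^{j_2}\p_s^ig|\le C\jF^{-m}\qquad(i\le k,\ j_1+j_2\le m).
\]

\emph{Step 1: Local estimates.} We use Lemma \ref{LA2} for $F\le1$, and interior estimates on unit boxes in $(z,\psi)$ for $F\ge1$. In the latter region each derivative $F\p_F$ costs one power of decay. Together with \eqref{Deq} and Lemma \ref{L3}(iii), these estimates give $W/\hF-1\in\cS^0_m$. They also give the implication
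\begin{equation}\label{imp}
(P+lb)G\in\cS^0_{m^*},\quad |G|\le C\hF\jF^{-m^*}\quad\Longrightarrow\quad G/\hF\in\cS^0_m,\quad hG_{FF}\in\cS^0_m .
\end{equation}
The last inclusion is read off from the equation for $G$.

\emph{Step 2: Derivatives in $s$.} Let $k\le m$ and $l=\pm1$. We claim that
\begin{equation}\label{claim}
W/\hF-1\in\cS^k_{m^*},\quad f:=(P+lb)G\in\cS^k_{m^*},\quad |UG|\le C\hF\jF^{-m^*}\quad\Longrightarrow\quad G/\hF\in\cS^k_m .
\end{equation}
Indeed, $G_i=\p_s^iG$ solves
\begin{equation}\label{Gi}
(P+(l+i)b)G_i=f_i .
\end{equation}
Here $f_i-\p_s^if$ is a linear combination of $G_j/\hF$, $F\p_FG_j$ and $h\p_F^2G_j$ with $j<i$. Its coefficients are smooth functions of $s$, or multiples of $h^{-1}\p_s^rh$ and $\hF\p_s^rV$ with $r\le i$. By the hypothesis on $W$, they are bounded together with their derivatives along $U\p_s$ and $F\p_F$.

Suppose that the conclusion of \eqref{imp} is known for $G_j$, $j<i$, with a large index. Then $f_i$ lies in a class $\cS^0$ with a large index. Moreover $UG_i=U\p_sG_{i-1}$ has the bound required in Lemma \ref{L3}(i); for $i=0$ this bound is assumed. That lemma and \eqref{imp} give the conclusion for $G_i$, with a smaller index. After $k+1$ steps we obtain \eqref{claim}.

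Now $G=\p_sW$ solves $(P+b)G=b'\big(FW_F+2(1-W)\big)$, and $UG$ is bounded as required, by Step 1. So \eqref{claim} raises the order $k$ of regularity of $W$ by one. By induction, $W/\hF-1\in\cS^m_m$. Similarly, for $f\in\cS^m_{m^*}$, the solution of $(P-b)G=f$ given by Lemma \ref{L3}(ii) satisfies $G/\hF\in\cS^m_m$.

\emph{Step 3: Matching at $s_\pm$.} Since $m$ is arbitrary, the derivatives under consideration are Lipschitz in $s$ on each arc, and so have one-sided limits at $s_\pm$. These limits solve the ordinary differential equations obtained by putting $U=0$ in \eqref{Weq} and \eqref{Gi}. The difference $Z$ of the two limits $W_1,W_2$ of $W$ vanishes at $F=0$ and $F=\infty$, and solves
\[
-bFZ_F-h_1Z_{FF}+\Big(2b+\f{2-\p_F^2W_2}{h_1+h_2}\Big)Z=0 .
\]
The zero-order coefficient is positive by \eqref{near}, so $Z=0$. Likewise $V+(l+i)b>0$ at $s_\pm$. By induction on $i$, the two limits of $\p_s^iW$ agree, and so do those of $G_i$ if the $s$-derivatives of $f$ are continuous. For the same reason, $G$ vanishes on $s=s_\pm$ if $f$ does.

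\emph{Step 4: Return to $(s,Y)$.} We have $Y=\int_0^Fh^{-1}dF'$ and $\p_Y=h\p_F$, and the $s$-derivative at fixed $Y$ is $\p_s-(hY_s/F)\,F\p_F$. The coefficient $hY_s/F$ is bounded, with its derivatives along $\p_s$ and $F\p_F$. Hence the $s$-derivatives at fixed $Y$ of $1-h$ and of $h_Y=W_F/2$ are bounded and decay. Equation \eqref{heq} expresses $h_{YY}$ through these quantities. Differentiating it repeatedly in $Y$ gives $1-h\in\A_m$. The relation $W\sim\hF$ gives $h\sim\min(Y,1)$.

At $s_\pm$, the lower bound in \eqref{abs} follows from \eqref{near}. The maximum principle for \eqref{Deq} with $U=0$ gives $1-W\le(1+F/r_{12})^{-12}$. Moreover
\begin{equation}\label{ode}
h-h_{YY}-1=b(1-h^2+Fh_Y)\qquad\text{at }s=s_\pm .
\end{equation}
Applying \eqref{ode} on intervals of length $\jY^{-1}$, we get the remaining bounds in \eqref{abs}.

For (ii), write $\varphi=h\int_0^YZ\,dY'$ and $G=h^2Z$. A direct computation, using \eqref{heq} and its $Y$-derivative, shows that
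\[
\cL\varphi=h^2\X Z-hZ_{YY}-3h_YZ_Y+\big(2-h-h_{YY}+b(2-h^2)\big)Z=(P-b)G,
\]
where $\X=U\p_s+(v/h)\p_Y$ in these variables. A function in $\A_{m^*}$ belongs to $\cS^m_m$. We may therefore take $G$ from Steps 2 and 3, and define $\varphi$ by the formula above. Then
\[
\varphi_Y=h_Y\int_0^YZ\,dY'+hZ,\qquad \varphi_{YY}=h_{YY}\int_0^YZ\,dY'+G_F .
\]
These functions and their $s$-derivatives are bounded and decay, and $\varphi=\varphi_Y=0$ at the wall. The higher $Y$-derivatives are controlled by the equation $\cL\varphi=f$.
\end{proof}

\section{Validity of the Prandtl-Hartmann expansion}

In this section $W=h^2$ is an attached layer and $N=1$. Proposition \ref{P1} will be applied a fixed finite number of times, so the smallness required of $a$ is absolute. We write $\Omega_0=\{0<d<2d_0\}$, and $o(1)$ denotes a quantity tending to zero uniformly as $\delta\to0$.

\subsection{The approximate solution}

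For $\bu=\nabla^\perp\psi$ we have
\[
\rot(\bu\cdot\nabla\bu+\bu-\delta^2\Delta\bu)=\cN(\psi):=\nabla^\perp\psi\cdot\nabla\Delta\psi+\Delta\psi-\delta^2\Delta^2\psi .
\]
In $\Omega_0$, with the curvature $\varkappa(s)$ and $J=1+\varkappa d$,
\[
\nabla^\perp\psi=\psi_d\,\bt-J^{-1}\psi_s\,\bn,\qquad \Delta=J^{-1}\p_dJ\p_d+(J^{-1}\p_s)^2 .
\]
We look for $\bu_a=\nabla^\perp\psi_a$ in the form
\[
\psi_a=\psi^O+\chi(d)\sum_{i=0}^{13}\delta^{i+1}\Psi^i(s,d/\delta),\qquad \psi^O=\sum_{i=0}^{13}\delta^i\psi^i ,
\]
where $\psi^i$ is bounded and harmonic in $\Omega$ for $i\ge1$. Put $\bu^O=\nabla^\perp\psi^O$, $U^i=\p_d\psi^i|_\Gamma$ and $\Theta=\int_Y^\infty(1-h)\,dY'$.

\begin{lemm}\label{L4}
For small $a$, we can choose $\Psi^i\in\A_{50}$ and $\psi^i\in C^{50}(\overline\Omega)$ such that $\bu_a=0$ and $\psi_a=0$ on $\Gamma$,
\begin{equation}\label{first}
\Psi^0=U\Theta,\qquad \psi^1|_\Gamma=-U\Theta(\cdot,0),\qquad \Psi^1_Y=U^1(h-1)\ \text{ at }s=s_\pm,
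\end{equation}
and $\cN(\psi_a)$ is supported in $\overline{\Omega_0}$, with $|\cN(\psi_a)|+\delta|\nabla\cN(\psi_a)|\le C\delta^{12}$. Moreover,
\[
\bu_a\cdot\nabla\bu_a+\bu_a-\delta^2\Delta\bu_a=\nabla p_a+\mathbf f_a,\qquad\|\mathbf f_a\|\le C\delta^{12}.
\]
\end{lemm}

\begin{proof}
Since $\Delta\psi^O=0$, every term of $\cN(\psi_a)$ contains a decaying factor $\Psi^i$ or one of its derivatives. Expand $J$ and the $\psi^i$ in powers of $d=\delta Y$. This gives
\[
\cN(\psi_a)=\chi\sum_{i=0}^{12}\delta^{i-1}R^i(s,Y)+O(\delta^{12}),
\]
where the remainder has gradient $O(\delta^{11})$. The terms containing derivatives of $\chi$ are part of the remainder, because $Y\ge d_0/\delta$ on their support.

For $i\le12$ let $\varphi^i=\Psi^i+\psi^{i+1}(s,0)+U^iY$. The choice \eqref{first} means $\varphi^0=UF$, and then $R^0=0$ is the $Y$-derivative of \eqref{PH}. For $i\ge1$,
\[
R^i=\p_Y\cL\varphi^i+S^i,
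\]
where $S^i$ decays and depends only on $\Psi^0,\dots,\Psi^{i-1}$ and $\psi^0,\dots,\psi^i$. We set $\varphi^i=U^iF+\varphi$, where $\varphi$ is the solution from Proposition \ref{P1}(ii) of
\[
\cL\varphi=\int_Y^\infty\big(S^i+\p_Y\cL(U^iF)\big)\,dY' .
\]
Then $R^i=0$, and $\varphi^i=\varphi^i_Y=0$ at $Y=0$. The function $\varphi^i-U^iY$ has a limit as $Y\to\infty$. We take this limit as the Dirichlet datum of $\psi^{i+1}$, which also determines $\Psi^i$. Finally we take $\Psi^{13}=-Ye^{-Y}U^{13}$, so that the boundary conditions hold exactly. Each stage uses finitely many derivatives and powers of decay of the previous stages.

We next check the last identity in \eqref{first}. Since $\p_d^2\psi^0=-\varkappa U$ on $\Gamma$, the function $S^1$ is the coefficient of $\delta^0$ in $\cN(\delta UF-\f12\delta^2\varkappa UY^2)$. To this order, $\Delta$ can be replaced by $\p_d^2+\varkappa\p_d$. Every term then has a factor $U$ that is not differentiated in $s$, so $S^1=0$ at $s_\pm$. By \eqref{ode}, $\cL(U^1F)=U^1(1+b)$ at $s_\pm$, which is independent of $Y$. Proposition \ref{P1}(ii) now gives $\varphi^1=U^1F$ there, as claimed.

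For the last assertion, let $\mathbf f_a=-\bt\,J^{-1}\int_d^{2d_0}J\cN(\psi_a)\,dd'$ in $\Omega_0$ and $\mathbf f_a=0$ elsewhere. Then $\rot\mathbf f_a=\cN(\psi_a)$. Outside $\Omega_0$, $\bu_a$ is the gradient of a single-valued harmonic function, because $\nabla\psi^i=O(|x|^{-2})$ for $i\ge1$. So $\bu_a\cdot\nabla\bu_a+\bu_a-\delta^2\Delta\bu_a-\mathbf f_a$ has zero curl and zero circulation, and it is a gradient.
\end{proof}

The next lemma collects all that we need to know about $M=\bu_a/H$. Note that $H\sim\min(d/\delta,1)$.

\begin{lemm}\label{L5}
We have $|M-\bu^E|\le C\delta$. There is a continuous function $\mu\ge0$ on $\Gamma$, independent of $\delta$ and with $\mu(s_\pm)\le C_0a$, such that each of the quantities
\begin{gather*}
|\nabla M-\nabla\bu^E|,\qquad |\bu_a\cdot\nabla H|,\qquad |H-\delta^2\Delta H-1|,\qquad \max_{|\xi|=1}\delta^2\nabla^2H(\xi,\xi),\\
d\,|\nabla(H-\delta^2\Delta H)|,\qquad d\,|\p_j(H^2\nabla M_j)|
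\end{gather*}
is at most $\mu(s)\jY^{-1}+o(1)$ in $\Omega_0$. Outside $\Omega_0$, the first is $o(1)$ and the others vanish.
\end{lemm}

\begin{proof}
The field $\bu_a-H\bu^O$ vanishes on $\Gamma$ and outside $\Omega_0$. By Taylor expansion, it equals $\delta\mathbf r(s,Y)+O(\delta^2)$, where
\[
\mathbf r\cdot\bt=(1-h)(U^1-\varkappa UY)+\Psi^1_Y,\qquad \mathbf r\cdot\bn=-(1-h)\big(bY-\Psi^0_s(s,0)\big)-\Psi^0_s .
\]
The expansion holds with four derivatives in $(s,Y)$ and with the weight $\jY^8$. Dividing by $H$ costs one derivative. So $M=\bu^O+\delta\bm(s,Y)+O(\delta^2)$ in the same sense with three derivatives, where $\bm=\mathbf r/h$. At $s_\pm$, \eqref{first} gives
\begin{equation}\label{mstag}
\bm=-b\,\f{(1-h)(Y-\Theta(s,0))+\Theta}{h}\,\bn ,
\end{equation}
and the numerator vanishes at $Y=0$. In $\Omega_0$ we therefore have
\[
\nabla M=\nabla\bu^E+\bn\otimes\bm_Y+o(1),\qquad \bu_a\cdot\nabla H=Uhh_s+vh_Y+o(1),\qquad \delta^2\nabla^2H=h_{YY}\,\bn\otimes\bn+o(1),
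\]
and also
\begin{gather*}
d\,|\nabla(H-\delta^2\Delta H)|\le Y|\p_Y(h-h_{YY})|+o(1),\\
d\,|\p_j(H^2\nabla M_j)|\le C_0Y\big(|h_Y|\,|\nabla\bu^E(s,0)|+|h_Y||\bm_Y|+|\bm_{YY}|\big)+o(1).
\end{gather*}
Since $h\le1$, we have $h_{YY}\le|h-h_{YY}-1|$. We can thus take for $\mu(s)$ the supremum over $Y$ of
\[
C_0\jY^2\Big(\sum_{i\le1}|\p_Y^i(h-h_{YY}-1)|+|Uhh_s+vh_Y|+|h_Y|\big(|\nabla\bu^E(s,0)|+|\bm_Y|\big)+|\bm_Y|+|\bm_{YY}|\Big).
\]
At $s_\pm$ we have $U=0$ and $v=-bF$, and $\nabla\bu^E$ is symmetric with eigenvalues $\pm b$. By \eqref{ode} and \eqref{mstag}, every term above then carries a factor $b$. The bounds \eqref{abs} give $\mu(s_\pm)\le C_0a$.
\end{proof}

\subsection{A priori estimates}

Let $\mathbb P$ be the Leray projection in $L^2(\Omega)$, and set
\[
\bL\bw:=\bu_a\cdot\nabla\bw+\bw\cdot\nabla\bu_a+\bw-\delta^2\Delta\bw,\qquad \mathcal V:=\{\bw\in H^2(\Omega)\cap H^1_0(\Omega):\ \dv\bw=0\}.
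\]

\begin{prop}[Uniform linear stability]\label{P2}
If $a$ is small, then for all sufficiently small $\delta$ the operator $\mathbb P\bL:\mathcal V\to\mathbb PL^2(\Omega)$ is bijective, and
\begin{equation}\label{lin}
\|\bw\|+\delta\|\nabla\bw\|+\delta^3\|\nabla^2\bw\|\le C\|\mathbb P\bL\bw\| .
\end{equation}
\end{prop}

For $\bw\in\mathcal V$, write $\bw=\nabla^\perp\phi$ with $\phi|_\Gamma=0$, and define
\[
q:=\phi/H,\qquad \|q\|_*^2:=\|\nabla q\|^2+\delta^2\|\sqrt H\,\nabla^2q\|^2 .
\]
Since $\phi$ vanishes to second order on $\Gamma$, the quotient $q$ is in $H^2(\Omega_0)$ and vanishes on $\Gamma$. We have $d|\nabla H|+\delta d|\nabla^2H|+\delta|\nabla H|\le C$. So Hardy's inequality $\|q/d\|_{L^2(\Omega_0)}\le C\|\nabla q\|$ gives
\begin{equation}\label{wq}
\|\bw\|+\delta\|\nabla\bw\|\le C\|q\|_* .
\end{equation}

\begin{lemm}\label{L6}
If $a$ is small, there is a bounded set $\Omega'\subset\Omega$ such that, for small $\delta$ and all $\bw\in\mathcal V$,
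\[
\|q\|_*\le C\big(\|\mathbb P\bL\bw\|+\|q\|_{L^2(\Omega')}\big).
\]
\end{lemm}

\begin{proof}
By density, we may assume that $\phi$ is smooth and constant near infinity. Let $\chi_R(x)=\chi(d_0|x|/R)$ and
\[
\rho=\exp(-\Lambda\chi_R\arctan\Phi),\qquad \lambda=\f{\Lambda\chi_R}{1+\Phi^2},
\]
where $\Lambda$ and $R$ will be chosen large and independent of $\delta$. Then
\begin{equation}\label{rho}
\nabla\rho=-\rho\big(\lambda\bu^E+O(\Lambda/R)\big).
\end{equation}
Let $\Omega'=\Omega\cap\{|x|<2R\}$, which contains $\Omega_0$ and the set where $\nabla\rho\ne0$. We write $\approx$ for equality up to \emph{negligible} terms, meaning terms bounded by
\[
o(1)\|q\|_*^2+C_{\Lambda,R}\|q\|_{L^2(\Omega')}\|q\|_* .
\]
By Hardy's inequality, $\int_{\Omega'}q^2/d$ is negligible. We shall estimate from below
\[
Q:=\int_\Omega\bL\bw\cdot\nabla^\perp(\rho q)=-\int_\Omega\big(\bu_a\cdot\nabla\Delta\phi+\bw\cdot\nabla\Delta\psi_a+\Delta\phi-\delta^2\Delta^2\phi\big)\rho q=:Q_1+Q_2+Q_3,
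\]
where $Q_1$ contains the two transport terms, $Q_2$ the friction and $Q_3$ the viscosity. Subscripts $j,k$ on $q$ denote derivatives.

\emph{Step 1: Transport.} We have
\[
\bu_a\cdot\nabla\Delta\phi+\bw\cdot\nabla\Delta\psi_a=\dv(\bu_a\Delta\phi-\phi\Delta\bu_a)=\p_j\p_k\big((\bu_a)_j\p_k\phi-\phi\,\p_k(\bu_a)_j\big).
\]
When we substitute $\bu_a=HM$ and $\phi=Hq$, the derivatives of $H$ inside the last bracket cancel. This proves \eqref{key}. Since $H=q=0$ on $\Gamma$, we obtain
\[
Q_1=\int H^2\big(q\,\p_kM_j-M_jq_k\big)\,\p_j\p_k(\rho q).
\]
In the first term we integrate by parts in $x_j$. In the second we expand $\p_j\p_k(\rho q)$, write $q_kq_{jk}=\f12\p_j|\nabla q|^2$, and use $\dv(H^2M)=\bu_a\cdot\nabla H$. The result is
\begin{align*}
Q_1\approx{}&\int\rho\Big[\f12(\bu_a\cdot\nabla H)|\nabla q|^2-H^2\p_kM_j\,q_jq_k-q\,q_k\,\p_j(H^2\p_kM_j)\Big]\\
&-\int H^2\Big[\f12(M\cdot\nabla\rho)|\nabla q|^2+(M\cdot\nabla q)(\nabla\rho\cdot\nabla q)\Big].
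\end{align*}
By \eqref{rho} and $M=\bu^E+O(\delta)$, the second line is at least
\[
\int\rho\Big(\f\lambda2H^2|\bu^E|^2-\f{C\Lambda}R\Big)|\nabla q|^2
\]
up to negligible terms. Here $C$ does not depend on $\Lambda$ or $R$.

\emph{Step 2: Friction and viscosity.} First,
\[
Q_2=\int\nabla(Hq)\cdot\nabla(\rho q)\approx\int\rho\big(H|\nabla q|^2+q\nabla H\cdot\nabla q\big).
\]
On $\Gamma$ we have $\Delta\phi=2H_dq_d$. By Green's formula and \eqref{wq},
\[
Q_3\approx\delta^2\int\rho\big(H\Delta q+2\nabla H\cdot\nabla q+q\Delta H\big)\Delta q+2\delta^2\int_\Gamma\rho H_dq_d^2 .
\]
We integrate the three interior terms by parts. For the first we use $(\Delta q)^2-|\nabla^2q|^2=\p_j\p_k(q_jq_k)-\Delta|\nabla q|^2$; no boundary term appears, because $H=0$ and $\nabla H$, $\nabla q$ are normal on $\Gamma$. The terms in which a derivative falls on $\rho$ are negligible, since $\delta|\nabla H|+\delta^2|\nabla^2H|\le C$. We get
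\begin{align*}
\delta^2\int\rho H(\Delta q)^2&\approx\delta^2\int\rho\big[H|\nabla^2q|^2+\nabla^2H(\nabla q,\nabla q)-\Delta H|\nabla q|^2\big],\\
2\delta^2\int\rho\,\nabla H\cdot\nabla q\,\Delta q&\approx\delta^2\int\rho\big[\Delta H|\nabla q|^2-2\nabla^2H(\nabla q,\nabla q)\big]-\delta^2\int_\Gamma\rho H_dq_d^2,\\
\delta^2\int\rho\,q\,\Delta H\,\Delta q&\approx-\delta^2\int\rho\big[\Delta H|\nabla q|^2+q\nabla\Delta H\cdot\nabla q\big].
\end{align*}
Adding these,
\begin{align*}
Q_2+Q_3\approx{}&\int\rho\Big[\delta^2H|\nabla^2q|^2+(H-\delta^2\Delta H)|\nabla q|^2-\delta^2\nabla^2H(\nabla q,\nabla q)\\
&\qquad+q\,\nabla(H-\delta^2\Delta H)\cdot\nabla q\Big]+\delta^2\int_\Gamma\rho H_dq_d^2 .
\end{align*}
The boundary term is nonnegative.

\emph{Step 3: The layer terms.} By Lemma \ref{L5}, the terms containing an undifferentiated $q$ are bounded, up to negligible terms, by $C_0\int_{\Omega_0}\rho\mu\jY^{-1}(|q|/d)|\nabla q|$. On each normal segment, Hardy's inequality with the nonincreasing weight $\jY^{-1}$ gives
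\[
\int_0^{2d_0}\jY^{-1}\f{q^2}{d^2}\,dd\le4\int_0^{2d_0}\jY^{-1}q_d^2\,dd .
\]
On such a segment $\rho J=\rho(s,0)(1+O(d))$, and $d\jY^{-1}\le\delta$. So the variation of $\rho J$ produces only negligible terms. Using Lemma \ref{L5} for the other terms as well, we find that, up to negligible terms,
\begin{equation}\label{gard}
Q\ge\int\rho\Big[\delta^2H|\nabla^2q|^2+\Big(1-\f{C\Lambda}R+H^2\Big(\f\lambda2|\bu^E|^2-|\nabla\bu^E|\Big)\Big)|\nabla q|^2\Big]-C_0\int_{\Omega_0}\rho\mu\jY^{-1}|\nabla q|^2 .
\end{equation}

\emph{Step 4: Choice of the parameters.} Let $a$ be so small that the compact sets
\[
\Sigma_1=\{x\in\overline\Omega:\ |\nabla\bu^E|\ge1/8\},\qquad \Sigma_2=\{s\in\Gamma:\ C_0\mu(s)\ge1/4\}
\]
do not contain $s_\pm$. Then $|\bu^E|\ge c>0$ on $\Sigma_1$ and on the normal segments over $\Sigma_2$. We take $R$ large enough that $\chi_R=1$ on these sets.

For large $\Lambda$, half of the term $\f\lambda2H^2|\bu^E|^2$ dominates $H^2|\nabla\bu^E|$ on $\Sigma_1$. Over $\Gamma\setminus\Sigma_2$, the last integrand in \eqref{gard} is at most $\f14\rho|\nabla q|^2$. Over $\Sigma_2$, its part with $Y\ge1$ is absorbed by the $\lambda$ term for large $\Lambda$, since $H\ge c$ there. For its part with $Y\le1$, we use
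\[
\int_0^1g^2\,dY\le\eta\int_0^1Yg_Y^2\,dY+C_\eta\int_0^1Y^2g^2\,dY .
\]
This follows from $\int_0^\infty g^2\le4\int_0^\infty Y^2g_Y^2$, after cutting off $g$ at a small scale. We apply it on each normal segment to the components of $\nabla q$, noting that $H\sim Y$ and $\rho J=\rho(s,0)(1+o(1))$ for $Y\le1$. With $\eta$ small and then $\Lambda$ large, this part is absorbed by half of $\delta^2H|\nabla^2q|^2$ and by the remaining $\lambda$ term. Finally we choose $R$ with $C\Lambda/R\le1/8$.

We conclude that $Q\ge\f12(\min\rho)\|q\|_*^2$, up to negligible terms. On the other hand, $\nabla^\perp(\rho q)$ is divergence free and tangent to $\Gamma$. Hence $Q\le C\|\mathbb P\bL\bw\|\,\|\nabla q\|$, by Poincar\'e's inequality on $\Omega'$. The lemma follows.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P2}}]
We first show that $\|q\|_*\le C\|\mathbb P\bL\bw\|$ for small $\delta$. Otherwise there are $\delta_n\to0$ and $\bw_n$ with $\|q_n\|_*=1$ and $\|\mathbb P\bL\bw_n\|\to0$. Along a subsequence, $\nabla q_n\rightharpoonup\nabla q$ in $L^2(\Omega)$ and $q_n\to q$ in $L^2(\Omega')$, with $q|_\Gamma=0$. By Lemma \ref{L6}, $q\ne0$. On compact subsets of $\Omega$, $H\to1$ and $\bu_a\to\bu^E$ in $C^2$. So $\omega=\Delta q$ satisfies
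\[
\bu^E\cdot\nabla\omega+\omega=0\quad\text{in }\mathcal D'(\Omega).
\]

Let $X_t$ be the flow of $\bu^E$, which preserves $\Omega$ and area. For $\zeta\in C_c^\infty(\Omega)$, the equation gives $\langle\omega,\zeta\circ X_t\rangle=e^t\langle\omega,\zeta\rangle$. Along a trajectory, $\Phi$ increases at the rate $|\bu^E|^2$. The total time spent in the compact set $\Sigma_1$ is therefore bounded, uniformly over all trajectories. It follows that $|\nabla X_t|\le Ce^{t/8}$ for $t\ge0$, and so
\[
e^t|\langle\omega,\zeta\rangle|\le\|\nabla q\|\,\|\nabla(\zeta\circ X_t)\|\le Ce^{t/8}\|\nabla\zeta\| .
\]
Letting $t\to\infty$ gives $\omega=0$. Thus $q$ is harmonic in $\Omega$, has finite Dirichlet integral and vanishes on $\Gamma$. Hence $q=0$, a contradiction.

By \eqref{wq}, the first two terms in \eqref{lin} are now controlled. Since $|\bu_a|+\delta|\nabla\bu_a|\le C$, the $H^2$ estimate for the Stokes system \cite{Ga} gives
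\[
\delta^2\|\nabla^2\bw\|\le C\big(\|\mathbb P\bL\bw\|+\|\nabla\bw\|+\delta^{-1}\|\bw\|\big)\le C\delta^{-1}\|\mathbb P\bL\bw\| .
\]
This proves \eqref{lin}. On divergence-free fields in $H^1_0(\Omega)$, the form of $\bu_a\cdot\nabla+1-\delta^2\Delta$ is coercive. The form of $\bw\mapsto\bw\cdot\nabla\bu_a$ is compact, because $\nabla\bu_a\to0$ at infinity. Weak solutions with $L^2$ data belong to $\mathcal V$. Surjectivity therefore follows from injectivity by the Fredholm alternative.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Let $1/K$ be the smallest of the finitely many absolute bounds imposed on $a$ above. The assertions on $h$ in (1) are contained in Proposition \ref{P1}.

\emph{Step 1: Existence.} The field $\bu^\eps=\bu_a+\bw$ solves \eqref{NS} if and only if
\[
\bw=-(\mathbb P\bL)^{-1}\mathbb P(\mathbf f_a+\bw\cdot\nabla\bw),\qquad\bw\in\mathcal V .
\]
We have $\|\bw_1\cdot\nabla\bw_2\|\le C\|\bw_1\|_{H^2}\|\bw_2\|_{H^2}$. By Lemma \ref{L4} and Proposition \ref{P2}, the right-hand side is a contraction of the ball $\|\bw\|_{H^2}\le\delta^4$ for small $\delta$. Its fixed point satisfies $\|\bw\|_{H^2}\le C\delta^9$. It is the only solution in this ball, so it is isolated.

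The stream function $\phi$ of $\bw$ satisfies $\phi=\phi_d=0$ on $\Gamma$ and
\[
\delta^2\Delta^2\phi=\cN(\psi_a)+(\bu_a+\bw)\cdot\nabla\Delta\phi+\bw\cdot\nabla\Delta\psi_a+\Delta\phi .
\]
Here $|\nabla^k\Delta\psi_a|\le C\delta^{-1-k}$ for $k\le2$. On bounded subsets of $\Omega$, the right-hand side is $O(\delta^7)$ in $L^2$, so $\phi=O(\delta^5)$ in $H^4$ by elliptic regularity. The right-hand side is then $O(\delta^5)$ in $H^1$, so $\phi=O(\delta^3)$ in $H^5$. Thus
\begin{equation}\label{C3}
\|\phi\|_{C^3(\overline{\Omega_0})}\le C\delta^3 .
\end{equation}

\emph{Step 2: The expansion.} By Step 1, $|\bw|\le C\delta^3\min(d,1)\le C\delta H$. Together with $|M-\bu^E|\le C\delta$, this gives the first bound in \eqref{m1}. The second follows from $\|\bu^O-\bu^E\|\le C\delta$ and the fact that the layer terms are $O(\delta^{1/2})$ in $L^2$.

For $d\le d_0$, let $r=\psi^\eps-\delta UF(s,d/\delta)$. Then $r=r_d=0$ on $\Gamma$. By \eqref{first},
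\[
r_{dd}=\psi^O_{dd}+\sum_{i\ge1}\delta^{i-1}\Psi^i_{YY}+\phi_{dd},
\]
so \eqref{C3} gives $|r_{dd}|+|r_{sdd}|\le C$. This proves \eqref{m2} and \eqref{m3}. The function $Uh_Y(\cdot,0)$ has exactly two zeros, and both are simple. By \eqref{m2}, the same is true of the wall shear for small $\delta$.

\emph{Step 3: Absence of eddies.} We have $|r_d|\le Cd$ and $|r_s|\le Cd^2$. Also $h\sim\min(d/\delta,1)$, $\delta F\sim dh$ and $|F_s|\le CF$. Therefore
\[
\psi^\eps_d=h\big(U+O(\delta+d)\big),\qquad \psi^\eps_s=\delta F\big(b+O(|U|+\delta+d)\big).
\]
Since $U$ and $b$ have no common zero, there is $d_1>0$ such that $\nabla\psi^\eps\ne0$ for $0<d\le d_1$ and all small $\delta$. For $d\ge d_1$, $\bu^\eps\to\bu^E$ uniformly and $|\bu^E|\ge c$. So $\bu^\eps$ has no zero in $\Omega$. A closed streamline would bound, alone or together with $\Gamma$, a region containing a critical point of $\psi^\eps$; in the second case it is enough to note that $\psi^\eps$ would otherwise be monotone across the region and $\bu^\eps\cdot\bt$ would have one sign near $\Gamma$, contrary to \eqref{m2}. Hence there is no closed streamline. This proves (1).

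\emph{Step 4: The converse.} Here $N$ is arbitrary. Test \eqref{NS} against $\nabla^\perp[\zeta(s,d/\sqrt\eps)]$, with $\zeta\in C_c^\infty(\Gamma\times(0,\infty))$, and move all derivatives onto $\zeta$. By \eqref{m3}, $\bu^\eps\cdot\bt\to u=Uh$ and $\eps^{-1/2}\bu^\eps\cdot\bn\to v=-(UF)_s$ on the support of $\zeta$. In the limit we obtain
\[
\p_Y(uu_s+vu_Y+Nu-u_{YY})=0 .
\]
Letting $Y\to\infty$ identifies the bracket with $UU'+NU$. So $W=h^2$ solves \eqref{Weq} on the open arcs. It is smooth for $F>0$ by parabolic regularity, and $W\sim\hF$.

The bounded function $D=1-W$ equals $1$ at the wall and solves
\[
\X D-hD_{FF}+\Big(2b+\f{2N}{1+h}\Big)D=0 .
\]
The zero-order coefficient is bounded, and has a positive lower bound as $t\to-\infty$. The maximum principle, applied from times $t_0\to-\infty$, gives $D\ge0$. Thus $W$ is an attached layer, and the proof of Theorem \ref{T2} is complete. \qed

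\begin{appendices}

\section{Estimates near the wall}

Higher regularity up to the wall was proved in related settings in \cite{GI1,WZ,GLY}. We need a local version, with uniform constants and no sign condition on the pressure gradient.

\begin{lemm}\label{LA1}
Let $G$ be a classical solution of $G_z-\alpha G_{\psi\psi}+VG=f$ in $(-1,1)\times(0,1)$, where $\alpha\sim\sqrt\psi$. Assume that $|G|\le A\psi^{-1/2}$ and that $\sup|G|/\psi$ is finite. Then the following hold for $z\ge-1/2$, with $C$ independent of $\sup|G|/\psi$.

{\rm(i)} If $\psi^{3/2}V\to0$ uniformly as $\psi\to0$, and $|f|\le A\psi^{-1/2}$, then $|G|\le CA\psi^{1/2}$.

{\rm(ii)} If $|V|\le C/\psi$ and $|f|\le A$, then $|G|\le CA\psi$.
\end{lemm}

\begin{proof}
It suffices to consider $\psi\le\eta$ with $\eta$ small. There $\psi^{1/2}$ is a positive strict supersolution, so the comparison principle holds for functions that are $O(\psi)$. Take $B=\psi^{1/2}$ in case (i) and $B=\psi-\psi^{5/4}$ in case (ii). Then $-\alpha B''+VB$ is at least $\psi^{-1/2}$ in case (i), and at least $1$ in case (ii).

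Let $S=\sup(1+z)^2|G|/B$, which is finite. The function $(1+z)^2G$ solves the same equation with right-hand side $(1+z)^2f+2(1+z)G$, and
\[
(1+z)|G|\le\big(SB\cdot A\psi^{-1/2}\big)^{1/2}\le(SA)^{1/2}.
\]
Comparison with a multiple of $B$ gives $S\le C(A+(SA)^{1/2})$, and so $S\le CA$.
\end{proof}

\begin{lemm}\label{LA2}
Let $g(z)$ be smooth, and let $w\sim\min(\psi,1)$ be a smooth solution of
\[
w_z-\sqrt w\,w_{\psi\psi}=2g-2N\sqrt w\qquad\text{in }(-1,1)\times(0,\infty).
\]
Then, for $|z|\le1/2$, the functions $\p_z^i(\psi\p_\psi)^j(w/\psi)$ are bounded for $\psi\le1$, and the functions $\p_z^i\p_\psi^jw$ are bounded for $\psi\ge1$. The bounds depend only on $i,j,N$, the constants in $w\sim\min(\psi,1)$, and finitely many derivatives of $g$.

Suppose further that $G_z-\sqrt w\,G_{\psi\psi}+VG=f$ and $|G|\le C\psi$ for $\psi\le2$, and that $\psi V$ and $f$ have bounded derivatives along $\p_z$ and $\psi\p_\psi$ up to order $m+3$. Then $G/\psi$ has bounded derivatives of this type up to order $m$, for $|z|\le1/2$ and $\psi\le1$.
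\end{lemm}

\begin{proof}
For $\psi\ge1$ we use interior estimates. For $\psi\le1$, each step below shrinks the $z$-interval slightly. The scaling $(z,\psi,w)\mapsto(r^{3/2}z,r\psi,rw)$ preserves the principal part and multiplies the right-hand side by $r^{1/2}$. Interior estimates on dyadic boxes therefore give
\begin{equation}\label{scal}
|\p_z^i\p_\psi^jw|\le C\psi^{1-j-3i/2}.
\end{equation}

\emph{Step 1: $\psi w_{\psi\psi}\to0$ as $\psi\to0$.} We follow Krylov's boundary argument \cite{Kr}. Let $m_1$ and $m_2$ be the infimum and supremum of $w/\psi$ on $\mathcal Q_r=(z_0-r^{3/2},z_0]\times(0,r)$, and let $\omega(r)=m_2-m_1$. Rescale to $r=1$ and $z_0=0$. One of the nonnegative functions $w-m_1\psi$ and $m_2\psi-w$, call it $w^*$, is at least $\omega(r)/4$ at $(-3/4,1/2)$. It satisfies $|w^*_z-\sqrt w\,w^*_{\psi\psi}|\le Cr^{1/2}$. By Harnack's inequality, $w^*\ge c_\eta\omega(r)-C_\eta r^{1/2}$ on $[-1/2,0]\times\{\eta\}$.

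For $z_1\in[-1/4,0]$, consider $\zeta=\psi+\psi^{3/2}-16\eta(z_1-z)$ on $[z_1-1/8,z_1]\times[0,\eta]$. For a fixed small $\eta$, we have $\zeta_z-\sqrt w\,\zeta_{\psi\psi}\le-c$, and $\zeta\le0$ at the wall and at the initial time. If $\omega(r)\ge C'r^{1/2}$ with $C'$ large, comparison gives $w^*\ge c\,\omega(r)\psi$ at $z=z_1$. Hence in all cases
\[
\omega(\eta r)\le(1-c)\,\omega(r)+Cr^{1/2},
\]
and $\omega(r)\to0$ uniformly. Interpolation with \eqref{scal} proves the claim.

\emph{Step 2: $w_z=O(\psi)$.} Let $w^\tau=w(z+\tau,\psi)$. The quotient $(w^\tau-w)/\tau$ is $O(\psi^{-1/2})$ uniformly in $\tau$, by \eqref{scal}, and is $O(\psi)$ for each fixed $\tau$. It solves the equation of Lemma \ref{LA1} with bounded $f$, with $\alpha=\sqrt{w^\tau}$, and with
\[
V=\f{2N-w_{\psi\psi}}{\sqrt{w^\tau}+\sqrt w}.
\]
By Step 1, part (i) of that lemma applies, so $w_z$ is bounded. The equation now gives $|w_{\psi\psi}|\le C\psi^{-1/2}$. Thus $|V|\le C/\psi$, and part (ii) gives $|w_z|\le C\psi$.

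\emph{Step 3: Higher derivatives.} Let $w_k=\p_z^kw$, and suppose that $w_1,\dots,w_k=O(\psi)$. Differentiating $w_{\psi\psi}=2N+(w_z-2g)/\sqrt w$ in $z$, we find
\[
\p_zw_k-\sqrt w\,\p_\psi^2w_k+\f gw\,w_k=f_k .
\]
Here $f_k$ is a polynomial in $w_i$ ($1\le i\le k$) and $w_i/w$ ($1\le i\le\max(k-1,1)$), with smooth coefficients depending on $z$. In particular $f_k$ is bounded. Interior estimates on dyadic boxes, iterated, give
\begin{equation}\label{scal2}
|(\psi^{3/2}\p_z)^i(\psi\p_\psi)^jw_k|\le C\psi ,
\end{equation}
and so $w_{k+1}=O(\psi^{-1/2})$.

Both $\p_zf_k$ and $\sqrt w\,\p_\psi^2w_k$ are $O(1+|w_{k+1}|)$. Hence the difference quotients of $w_k$ solve the equation of Lemma \ref{LA1}, with $V=O(1/\psi)$ and with a right-hand side that is $O(1+\sup_z|w_{k+1}|)$. Part (i) shows that $w_{k+1}$ is bounded, and part (ii) then gives $w_{k+1}=O(\psi)$. Induction on $k$ and \eqref{scal2} prove the first assertion.

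For the linear equation, suppose that $G_i=\p_z^iG=O(\psi)$ for $i\le k$. Then $G_k$ solves the same equation, with a right-hand side formed from $\p_z^kf$ and from $G_i/\psi$, $\sqrt w\,\p_\psi^2G_i$ with $i<k$. The equations for the $G_i$ show that this right-hand side is bounded, and that its $z$-derivative is $O(1+|G_{k+1}|)$. The argument of Step 3 then applies to $G_k$ in place of $w_k$, and gives the second assertion.
\end{proof}

\end{appendices}

\end{document}
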